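\documentclass[oneside,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}\setlist{nosep}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\dist}{\mathsf{d}}
\DeclareMathOperator{\hull}{Hull}
\newcommand*{\C}{\mathcal C}
\newcommand*{\F}{\mathcal F}
\newcommand*{\N}{\mathcal N}
\newcommand*{\g}{\mathfrak g}
\newcommand*{\fa}{\mathfrak a}
\newcommand*{\fb}{\mathfrak b}
\newcommand*{\eps}{\varepsilon}

\title{Constructing systems of walls from coarse medians}
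\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct walls in an arbitrary quasigeodesic coarse median space of finite rank. By dualising them, we show that every such space is equivariantly quasiisometric to an injective metric space, and that it is a strong coarse median space of the same rank. This removes the hypothesis ``strong'' from a theorem of Petyt--Zalloum.

We also show that the rank is automatically finite in bounded geometry. Hence every finitely generated group with a coarsely invariant coarse median acts properly coboundedly on an injective space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Bowditch's \emph{coarse median spaces} \cite{Bow13} give a common setting for hyperbolic groups, cubical groups, and mapping class groups. The definition is algebraic: apart from a Lipschitz condition, it asks only that a ternary operator obey the laws of a median algebra up to bounded error. It provides no walls, and it does not describe the metric on the interval between two points.

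The finer nonpositive-curvature properties of the examples have therefore been proved under additional hypotheses. Haettel--Hoda--Petyt used a hierarchy structure to produce actions on injective metric spaces \cite{HHP23}. Petyt--Zalloum, with their generalisation of Sageev's construction, extended this to \emph{strong} coarse median spaces, in which the hull of each finite set is assumed to be quasiisometric to a CAT(0) cube complex \cite[Thm~7.13, Cor.~7.14]{PZ24}. To our knowledge, theirs is the most general result of this kind. In this article we build walls directly from Bowditch's axioms, and find that no additional hypothesis is needed.

\subsection{Injective duals}

A metric space is \emph{injective} if every family of closed balls $B(x_i,r_i)$ with $\dist(x_i,x_j)\le r_i+r_j$ has a common point. A connected graph is \emph{Helly} if its vertex set has this property for integer radii; we do not require local finiteness. Our main result is proved in Section~\ref{sec:dual}.

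\begin{introthm}\label{thm:injective}
Let $S$ be a quasigeodesic coarse median space of finite rank. There is a quasimedian quasiisometry $S\to X$, where $X$ is both a Helly graph and a median algebra. In particular, $S$ is quasiisometric to an injective space.

If a group $G$ quasiacts on $S$ by uniformly quasimedian maps, then $X$ can be chosen so that $G$ acts on it by median-preserving isometries and $S\to X$ is coarsely equivariant.
\end{introthm}

The theorem is false in infinite rank (Example~\ref{eg:hilbert}). If $S$ has rank at most $n$, then $X$ is also $(n,\delta)$--hyperbolic in the sense of J\o rgensen--Lang \cite{JL22}. We deduce this from a general statement about dual spaces, Proposition~\ref{prop:higher}, which answers the first question on higher-rank hyperbolicity in \cite[\S8]{PZ24}.

\subsection{Cubical duals}

Hulls of finite sets are known to have cubical approximations in hierarchically hyperbolic spaces \cite{BHS21} and under a related set of axioms \cite{Bow18}. The existence of such approximations has since been taken as a hypothesis, under the names \emph{quasicubical intervals} \cite{HHP23}, \emph{locally quasicubical} \cite{DZ22}, and \emph{strong} \cite{PZ24}. In Section~\ref{sec:cubulating} we show that it always holds.

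\begin{introthm}\label{thm:strong}
Every quasigeodesic coarse median space of rank at most $n$ is a strong coarse median space of rank at most $n$. That is, the hull of each finite subset $A$ admits a quasimedian quasiisometry to a CAT(0) cube complex of dimension at most $n$, with constants depending only on $|A|$ and the parameters of the space.
\end{introthm}

By the definition of rank, the dimension bound is optimal. For $n=1$ the theorem is a form of Gromov's tree approximation lemma.

\subsection{Groups}

For finitely generated groups, the hypothesis on rank can be removed as well. The following is proved in Section~\ref{sec:bounded}.

\begin{introthm}\label{thm:rank}
Every coarse median on a connected graph of bounded degree has finite rank.
\end{introthm}

In this setting, Niblo--Wright--Zhang characterised finite rank by the growth of intervals \cite{NWZ21}. For groups, Munro--Petyt bounded the least rank of a coarse median by the virtual cohomological dimension \cite{MP24}.

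\begin{introcor}\label{cor:groups}
Let $G$ be a finitely generated group with a coarse median. Then $G$ is a strong coarse median space, and is quasiisometric to an injective space. If the left translations of $G$ are uniformly quasimedian, then $G$ acts properly coboundedly on an injective space.
\end{introcor}

In the latter case, it follows from \cite{Lan13,AB95}, as explained in \cite{HHP23}, that:
\begin{itemize}
\item $G$ is semihyperbolic and has soluble conjugacy problem;
\item $G$ has only finitely many finite subgroups up to conjugacy;
\item every polycyclic subgroup of $G$ is undistorted and virtually abelian.
\end{itemize}
The invariance assumption cannot be dropped. The $(3,3,3)$ triangle group has a coarse median, being quasiisometric to $\mathbb Z^2$, but it has no proper cobounded action on an injective space \cite{Hod23}. Nor can the Helly graph in Theorem~\ref{thm:injective} always be locally finite, because there is a hierarchically hyperbolic group that is not Helly \cite{HV24}.

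\subsection{Further discussion of the proofs}

In \cite{PZ24}, cubical approximations are used twice: to construct walls, and to show that the space is coarsely dense in its dual. We replace the first use by Proposition~\ref{prop:separation}, which says that any two distant coarsely convex sets are separated by a pair of coarsely convex halfspaces. We replace the second by the following coarse Helly theorem. Statements of this type were known for hyperbolic spaces \cite{CDV17} and hierarchically hyperbolic spaces \cite{HHP23}.

\begin{introthm}\label{thm:helly}
For each quasigeodesic coarse median space $S$ of finite rank there is a constant $D'$ such that the following holds for all $K\ge1$. If the members of a family of $K$--coarsely convex sets are pairwise $K$--close and all meet one bounded set, then some point of $S$ is $D'K$--close to all of them.
\end{introthm}

Part~1 establishes these two tools. Part~2 begins by dualising all of our walls, which gives Theorem~\ref{thm:injective}. For Theorem~\ref{thm:strong} we must instead select enough walls to recover the metric while never allowing $n+1$ of them to cross pairwise. The proof of Theorem~\ref{thm:rank} is a separate counting argument.

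\section{Background on coarse medians}\label{sec:background}

We refer to \cite{Bow22,Rol98} for median algebras. A finite median algebra is the vertex set of a finite CAT(0) cube complex. Its \emph{rank} is the dimension of that complex, which is the largest number of pairwise crossing hyperplanes. Any two disjoint convex subsets are separated by a hyperplane. An identity holds in all median algebras if it holds in $\{0,1\}$, where the median is majority vote; every identity used below can be checked in this way. The size of a finitely generated median algebra is bounded in terms of the number of generators.

A map $f$ between metric spaces with ternary operators is \emph{$q$--quasimedian} if $f\mu(x,y,z)$ is always $q$--close to $\mu(fx,fy,fz)$. We write $\N_r(C)$ for the closed $r$--neighbourhood of $C$. A nonempty set $C$ is \emph{$K$--coarsely convex} if $\mu(y,y',x)\in\N_K(C)$ for all $y,y'\in C$ and all $x$.

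\begin{definition}[Coarse median]\label{def:cm}
A metric space $S$ with a coarsely Lipschitz ternary operator $\mu$ is a \emph{coarse median space} if there is a function $\kappa$ with the following property. For each finite $A\subset S$ there are a finite median algebra $M$, a map $f:A\to M$, and a $\kappa(|A|)$--quasimedian map $g:M\to S$, with $\dist(a,gf(a))\le\kappa(|A|)$ for all $a\in A$. It has \emph{rank at most $n$} if, for some $\kappa$, one can always take $M$ to have rank at most $n$.

It is \emph{strong of rank at most $n$} \cite[Def.~7.1]{PZ24} if one can moreover arrange that $M$ is the convex hull of $f(A)$, that $g$ is a $\kappa(|A|)$--quasiisometric embedding for the combinatorial metric, and that $g(M)$ is $\kappa(|A|)$--coarsely convex.
\end{definition}

We call a space \emph{quasigeodesic} if it is quasiisometric to a connected graph. Coarse medians can be transported along quasiisometries, and can be boundedly perturbed so as to be symmetric and satisfy $\mu(a,a,b)=a$ \cite{Bow13}. We therefore assume from now on that $S$ is the vertex set of a connected graph, and that $\mu$ has these two properties. Since distances are integers, $\mu$ is $L$--Lipschitz in each variable for some $L\ge1$. Except in Section~\ref{sec:bounded}, the rank is at most $n$, where $n\ge1$. A constant is \emph{uniform} if it depends only on $L$, $\kappa$, $n$, and the number $k$ fixed below.

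If $t$ is an expression built from $\mu$ and $\bar a$ is a tuple in $S$, then induction on $t$ shows that $t(\bar a)$ is close to $g(t(f\bar a))$. Thus each identity of median algebras holds in $S$ up to a uniform error. More generally, if every tuple in every finite median algebra of rank at most $n$ satisfies at least one of a finite list of identities, then every tuple in $S$ satisfies one of them up to a uniform error. We call this well-known principle \emph{transfer}.

Following \v Spakula--Wright \cite{SW17}, define iterated medians by
\[
\mu(a_0;x)=a_0,\qquad \mu(a_0,\dots,a_{j+1};x)=\mu\big(\mu(a_0,\dots,a_j;x),a_{j+1},x\big).
\]
In a median algebra this is the gate of $x$ to the convex hull of the $a_i$ (see \cite[Lem.~2.1]{PZ24}). For nonempty $A\subset S$, let
\[
\hull A=\{\mu(a_0,\dots,a_n;x)\,:\,a_i\in A,\ x\in S\}.
\]
This set increases with $A$. It contains $A$, and it contains $\mu(a,a',x)$ whenever $a,a'\in A$. The next lemma is a variant of \cite[Lem.~6.1]{Bow18}.

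\begin{lemma}\label{lem:hull_convex}
There is a constant $k_0=k_0(L,\kappa,n)$ such that $\hull A$ is always $k_0$--coarsely convex. If $C$ is $K$--coarsely convex and $A\subset\N_r(C)$, then $\hull A\subset\N_{(2L)^n(r+K)}(C)$.
\end{lemma}

\begin{proof}
In a finite median algebra of rank at most $n$, let $B$ be a minimal set whose convex hull contains a given point $z$, and suppose that $|B|\ge3$. For each $b\in B$ there is a halfspace that contains $z$ and misses $B\smallsetminus\{b\}$, and it must contain $b$. The corresponding hyperplanes cross pairwise, so $|B|\le n$. Hence $|B|\le n+1$ in all cases.

Now let $z=\mu(\mu(\bar a;x),\mu(\bar a';x'),s)$. In a finite median algebra of rank at most $n$, we have just seen that $z=\mu(\bar b;z)$ for some $(n+1)$--tuple $\bar b$ of entries of $\bar a$ and $\bar a'$. Transfer gives the first statement. For the second, the distances $d_j$ from $\mu(a_0,\dots,a_j;x)$ to $C$ satisfy $d_0\le r$ and $d_{j+1}\le Ld_j+Lr+K$.
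\end{proof}

Fix any $k\ge k_0$. From now on, a subset of $S$ is called \emph{convex} if it is $k$--coarsely convex. Hulls and singletons are convex.

\begin{lemma}[Hulls]\label{lem:hull}
There is a uniform $\lambda\ge1$ such that the following hold for convex sets $C,C'$.
\begin{enumerate}
\item If $A\subset\N_r(C)$, then $\hull A\subset\N_{\lambda(r+1)}(C)$. \label{i:near}
\item Each point of $\hull(C\cup C')$ is $\lambda$--close to some $\mu(y,y',x)$ with $y\in C$, $y'\in C'$. \label{i:join}
\end{enumerate}
\end{lemma}

\begin{proof}
Item~\eqref{i:near} follows from Lemma~\ref{lem:hull_convex}. For~\eqref{i:join}, consider an iterated median with entries in $C\cup C'$. If they all lie in $C$, then it is uniformly close to some $y\in C$, and $y=\mu(y,y',y)$ for any $y'\in C'$. The same goes for $C'$. Otherwise, sort the entries into a tuple $\bar a$ from $C$ and a tuple $\bar a'$ from $C'$. By transfer, the point is uniformly close to $\mu(\mu(\bar a;x),\mu(\bar a';x),x)$, and the first two arguments are uniformly close to $C$ and $C'$.
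\end{proof}

\begin{lemma}\label{lem:finite_helly}
There is a uniform nondecreasing function $e$ such that, given $m$ pairwise intersecting convex sets, some point is $e(m)$--close to all of them.
\end{lemma}

\begin{proof}
Take $e(1)=e(2)=0$. For $m\ge3$ and $i\le3$, let $x_i$ be $e(m-1)$--close to all but the $i^{\mathrm{th}}$ set. Then $\mu(x_1,x_2,x_3)$ is $(2Le(m-1)+k)$--close to all of the sets.
\end{proof}

\part{Walls in coarse median spaces}

\section{Gaps and cuts}\label{sec:cuts}

Our walls will be found by narrowing down the space between two convex sets. We first set up language for this.

\subsection{Gaps}

\begin{definition}[Gap]
A \emph{gap} is an ordered pair $\g=(U,V)$ of convex sets. Its \emph{width} is $\dist(U,V)$, which may be zero, and its \emph{reverse} is $(V,U)$. A \emph{subgap} of $\g$ is a gap $(U',V')$ with $U'\supset U$ and $V'\supset V$. Gaps $(U_1,V_1)$ and $(U_2,V_2)$ \emph{cross} if each of $U_1,V_1$ meets each of $U_2,V_2$.
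\end{definition}

Passing to a subgap cannot increase width. Crossing is preserved by reversing gaps and by passing to subgaps. The following plays the role of \cite[Prop.~7.8]{PZ24}.

\begin{lemma}[Rank]\label{lem:rank}
There is a uniform integer $\rho\ge1$ such that among any $n+1$ pairwise crossing gaps, one has width less than $\rho$.
\end{lemma}

\begin{proof}
Let the gaps be $(U_i,V_i)$. For each pair of them, choose a point in each of the four intersections. This gives a set $A$ of uniformly bounded size. Let $M,f,g$ be as in Definition~\ref{def:cm}. If the convex hulls of $f(A\cap U_i)$ and $f(A\cap V_i)$ were disjoint for every $i$, then hyperplanes separating them would cross pairwise, which is impossible in rank $n$. So for some $i$ these hulls share a point $z$. If $\bar a$ lists $A\cap U_i$, then $z=\mu(f\bar a;z)$. Hence $g(z)$ is uniformly close to $\mu(\bar a;g(z))$, and so to $U_i$. Similarly, it is uniformly close to $V_i$.
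\end{proof}

\begin{lemma}\label{lem:tighten}
Every gap of width at least $w\ge0$ has a subgap whose width lies in $[w,w+2\lambda]$.
\end{lemma}

\begin{proof}
Given $(U,V)$, let $U_0=U$ and $U_{t+1}=\hull\N_1(U_t)$. The numbers $\dist(U_t,V)$ decrease to zero, and by Lemma~\ref{lem:hull}\eqref{i:near} they do so in steps of at most $2\lambda$.
\end{proof}

The next lemma is a quantitative form of the Pasch property, which underlies the classical separation theorem for median algebras (see \cite{Rol98,Bow22}).

\begin{lemma}[Adding a point]\label{lem:pasch}
There is a uniform $\theta\in(0,1)$ with the following property. If $(U,V)$ has width $r\ge1/\theta$ and $x\in S$, then at least one of $(\hull(U\cup\{x\}),V)$ and $(U,\hull(V\cup\{x\}))$ has width at least $\theta r$.
\end{lemma}

\begin{proof}
Let $r'$ be the larger of the two widths. By Lemma~\ref{lem:hull}\eqref{i:join}, there are $u\in U$, $v\in V$, and $s,t\in S$ such that $p=\mu(u,x,s)$ is $(r'+\lambda)$--close to $V$ and $q=\mu(v,x,t)$ is $(r'+\lambda)$--close to $U$. Let $w=\mu(u,v,x)$. In a median algebra one has
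\[
\mu(u,q,w)=w=\mu(v,p,w).
\]
In $S$, the left-hand side is $(L(r'+\lambda)+k)$--close to $U$, and the right-hand side is equally close to $V$. By transfer, $r\le\beta(r'+1)$ for some uniform $\beta\ge1$. Take $\theta=\frac1{2\beta}$.
\end{proof}

\subsection{Cuts}

We allow the two halfspaces of a wall to overlap, as Hruska--Wise do in \cite{HW14}.

\begin{definition}[Cut]
A \emph{cut} is a gap $h=(h^-,h^+)$ such that the \emph{halfspaces} $h^\pm$ are proper subsets that cover $S$, and every edge of $S$ has both endpoints in one halfspace. It \emph{splits} a gap $(U,V)$ if $U\cap h^+=\varnothing=h^-\cap V$.

For cuts $h,h'$, write $h<h'$ if $h^-\cap h'^+=\varnothing$. A \emph{chain} is a sequence $h_1<\dots<h_m$. If $h<h'$ or $h=h'$, then we write $[h,h']$ for the gap $(h^-,h'^+)$.
\end{definition}

Every path from $h^-$ to $h^+$ meets $h^-\cap h^+$, so $h\not<h$. If $h<h'$, then $h^-\subset h'^-$ and $h^+\supset h'^+$. Hence $<$ is a strict partial order, and it is reversed by reversing the cuts. A cut $l$ splits $[h,h']$ exactly when $h<l<h'$. A cut that splits a subgap of $\g$ also splits $\g$, and if $h<h'$ both split $\g$, then $[h,h']$ is a subgap of $\g$. By considering a shortest path from $U$ to $V$, we see that
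\begin{equation}\label{eq:add}
\dist(U,V)\ge\dist(U,h^+)+\dist(h^-,V)\quad\text{whenever $h$ splits $(U,V)$.}
\end{equation}
Thus, for a chain $h_1<\dots<h_m$, the width of $[h_1,h_m]$ is at least the sum of the widths of the $[h_i,h_{i+1}]$. In particular, it is at least $m-1$.

\begin{proposition}[Separation]\label{prop:separation}
There is a uniform $c\in(0,1)$ such that every gap $(U,V)$ of width $R\ge1/c$ is split by a cut $h$ with $\dist(U,h^+)\ge cR$ and $\dist(h^-,V)\ge cR$.
\end{proposition}

\begin{proof}
Let $\eta=\theta/2$ and $\eps=\eta^{n+1}$. As we are free to decrease $c$, we may assume that $R$ exceeds any given uniform constant.

Call a gap of width $r$ \emph{thin} if it does not have two crossing subgaps of width at least $\eps r$. Let $\g_0$ be the given gap. Whenever $\g_j$ is not thin, let $\g_{j+1}$ and $\g'_{j+1}$ be subgaps witnessing this. If $\g_n$ were defined, then $\g'_1,\dots,\g'_n,\g_n$ would cross pairwise and have width at least $\eps^nR\ge\rho$, contradicting Lemma~\ref{lem:rank}. So there is a thin subgap of width $R'\ge\eps^{n-1}R$, which we rename $(U,V)$. Let
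\[
Y^-=\{x:\dist(\hull(U\cup\{x\}),V)\ge\theta R'\},\qquad
Y^+=\{x:\dist(U,\hull(V\cup\{x\}))\ge\theta R'\}.
\]
These sets cover $S$ by Lemma~\ref{lem:pasch}. As $Y^-$ misses $V$ and $Y^+$ misses $U$, both are nonempty.

We claim that $\dist(\hull Y^-,V)\ge\eps R'$. Given $x_0,\dots,x_n\in Y^-$, define
\[
W_0=\hull(U\cup\{x_0\}),\qquad W_j=\hull\big(W_{j-1}\cup\hull(U\cup\{x_j\})\big).
\]
Since $W_n\supset\hull\{x_0,\dots,x_n\}$, it is enough to prove by induction that $\dist(W_j,V)\ge\eta^{j+1}R'$. This holds for $j=0$. For $j\ge1$, the sets $U_1=W_{j-1}$ and $U_2=\hull(U\cup\{x_j\})$ are both at distance at least $r=\eta^jR'$ from $V$. Suppose that $\dist(W_j,V)<\eta r$. By Lemma~\ref{lem:hull}\eqref{i:join}, there are $u_i\in U_i$ and $s\in S$ with
\[
\dist(\mu(u_1,u_2,s),V)<\eta r+\lambda<\theta r.
\]
This median lies in both $\hull(U_1\cup\{u_2\})$ and $\hull(U_2\cup\{u_1\})$. By Lemma~\ref{lem:pasch}, the gaps
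\[
\big(U_1,\hull(V\cup\{u_2\})\big)\quad\text{and}\quad\big(U_2,\hull(V\cup\{u_1\})\big)
\]
must therefore have width at least $\theta r\ge\eps R'$. They cross, because the four intersections contain $U$, $V$, $u_1$, and $u_2$, respectively. This contradicts thinness and proves the claim. Symmetrically, $\dist(U,\hull Y^+)\ge\eps R'$.

Let $h^\pm=\hull\N_1(\hull Y^\pm)$. Every edge has an endpoint in $Y^-$ or $Y^+$, and so lies in $h^-$ or $h^+$. By Lemma~\ref{lem:hull}\eqref{i:near}, both $\dist(h^-,V)$ and $\dist(U,h^+)$ are at least $\eps R'-2\lambda\ge\frac12\eps^nR$.
\end{proof}

Applying the proposition to $(U,V)$, then to $(h^-,V)$, and so on, gives the following.

\begin{corollary}\label{cor:chains}
Every gap $(U,V)$ of width $R\ge c^{-m}$ is split by cuts $h_1<\dots<h_m$ such that the gaps $(U,h_1^+),[h_1,h_2],\dots,[h_{m-1},h_m],(h_m^-,V)$ all have width at least $c^mR$.
\end{corollary}

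\section{Ladders and the Helly property}\label{sec:helly}

Corollary~\ref{cor:chains} finds a chain inside a single gap. Here we show how to build a chain from many gaps, with a loss of width that does not depend on the length of the chain.

\begin{definition}[Ladder]
A sequence of gaps $(U_i,V_i)$ is a \emph{ladder} if $U_i\cap U_j$, $V_i\cap V_j$, and $V_i\cap U_j$ are nonempty whenever $i<j$.
\end{definition}

Write $\gamma=c^{2n+2}$.

\begin{lemma}\label{lem:ladder}
For each $m$ there exists $N=N(m,n)$ such that the following holds for all $r\ge\rho/\gamma$. Given a ladder of $N$ gaps of width at least $r$, there are indices $i_1<\dots<i_m$ and cuts
\[
u_1<v_1<u_2<\dots<u_m<v_m
\]
such that $[u_l,v_l]$ is a subgap of $(U_{i_l},V_{i_l})$ of width at least $\gamma r$. In particular, $\dist(U_{i_1},V_{i_m})\ge m\gamma r$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:chains}, the $i^{\mathrm{th}}$ gap is split by cuts $h^i_0<\dots<h^i_{2n+1}$ such that each $[h^i_s,h^i_{s+1}]$ has width at least $\gamma r$. Colour a pair $i<j$ by the least $s$ for which $h^i_{s+1}<h^j_s$, or by $*$ if there is none. If there are $m$ indices all of whose pairs have the same colour $s$, then we can take $[u_l,v_l]=[h^{i_l}_s,h^{i_l}_{s+1}]$. By Ramsey's theorem, it remains to rule out indices $j_0<\dots<j_n$ all of whose pairs have colour $*$.

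Given such indices, let $(U'_l,V'_l)=[h^{j_l}_{2(n-l)},h^{j_l}_{2(n-l)+1}]$. For $l<l'$, the ladder condition provides three of the four intersections needed for the corresponding gaps to cross. For the fourth, let $s=2(n-l)-1$. Since $s\ge2(n-l')+1$, we have
\[
U'_l\cap V'_{l'}\supset(h^{j_l}_{s+1})^-\cap(h^{j_{l'}}_s)^+\ne\varnothing.
\]
These $n+1$ gaps therefore contradict Lemma~\ref{lem:rank}. The final statement follows from~\eqref{eq:add}.
\end{proof}

\begin{theorem}[Helly]\label{thm:helly_convex}
There is a uniform constant $D$ with the following property. If $\F$ is a family of pairwise intersecting convex sets that all meet one bounded set, then some point is $D$--close to every member of $\F$.
\end{theorem}

\begin{proof}
Let $R$ be the least value of the integer-valued function $y\mapsto\sup_{C\in\F}\dist(y,C)$, attained at $x$. Thus $x$ is $R$--close to every member of $\F$, and every point of $S$ is at distance at least $R$ from some member. We assume that $R$ is larger than a suitable uniform constant, and find a contradiction.

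Let $\eps=\frac c{2\lambda}$. By Lemma~\ref{lem:ladder} with $m>\frac2{\gamma\eps}$, there is a uniform $N$ such that:
\begin{itemize}
\item[$(*)$] there is no ladder of $N$ gaps of width at least $\eps R$ with $\dist(U_i,V_j)\le2R$ for all $i,j$.
\end{itemize}

We first find a set of at most $N$ points whose hull comes close to every member of $\F$. Let $A_1=\{x\}$. If some $B_j\in\F$ has $\dist(\hull A_j,B_j)\ge\eps R$, then choose $a_j\in B_j$ with $\dist(x,a_j)\le R$, and let $A_{j+1}=A_j\cup\{a_j\}$. The gaps $(\hull A_j,B_j)$ form a ladder, because $a_i\in B_i\cap\hull A_j$ for $i<j$. By $(*)$, the process stops at a set $A\subset\N_R(x)$ with $|A|\le N$. Every member of $\F$ then meets the convex set
\[
H=\hull\N_{\eps R}(\hull A).
\]

We now use $A$ to build a second ladder. Let $e=e(N^2)$ be as in Lemma~\ref{lem:finite_helly}. For $j=1,\dots,N^2$ in turn, choose a point $y_j$ that is $e$--close to each of $H,C_1,\dots,C_{j-1}$, and then choose $C_j\in\F$ with $\dist(y_j,C_j)\ge R$. Proposition~\ref{prop:separation} gives a cut $h_j$ with $\dist(y_j,h_j^+)\ge cR$ and $\dist(h_j^-,C_j)\ge cR$. If $A$ were contained in $h_j^+$, then two applications of Lemma~\ref{lem:hull}\eqref{i:near} would give
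\[
cR\le\dist(y_j,h_j^+)\le e+\lambda(\eps R+\lambda+1)=\tfrac12cR+e+\lambda(\lambda+1),
\]
which is false for large $R$. So every $h_j^-$ meets $A$, and some $a\in A$ lies in $h_j^-$ for $N$ values of $j$.

For these values, let $(U_j,V_j)=(h_j^-,\hull\N_e(C_j))$. These gaps have width at least $cR-\lambda(e+1)\ge\eps R$. They form a ladder: for $i<j$ we have $a\in U_i\cap U_j$, and $C_i\cap C_j\subset V_i\cap V_j$, and $y_j\in V_i\cap U_j$. Finally, $\dist(U_i,V_j)\le\dist(a,C_j)\le2R$ for all $i,j$. This contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
Apply Theorem~\ref{thm:helly_convex} to the sets $\hull\N_K(C)$, where $C$ ranges over the family. By Lemma~\ref{lem:hull_convex}, each lies in the $2K(2L)^n$--neighbourhood of $C$.
\end{proof}

\part{Applications}

\section{The injective dual}\label{sec:dual}

\subsection{Dualising cuts}

Let us recall the construction of Petyt--Zalloum \cite[\S\S3--4]{PZ24}. Let $P$ be a set of bipartitions of a set $Z$. An \emph{ultrafilter} is a choice of one part from each bipartition such that the chosen parts intersect pairwise; each point of $Z$ determines one. Let $\C$ be a set of chains of nested bipartitions that contains the singletons and is closed under taking subsets. The distance between two ultrafilters is the supremal size of an element of $\C$ on all of whose members they disagree. If the points of $Z$ are at finite distance from each other, then $\C$ is a \emph{dualisable system of chains}, and its \emph{dual} is the metric space of ultrafilters at finite distance from $Z$. The system is \emph{$m$--gluable} if, whenever two of its elements concatenate to a chain, one can delete at most $m$ consecutive members at the junction to obtain an element of $\C$. We use the following facts \cite[Lem.~3.6, Thm~4.9]{PZ24}.
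\begin{itemize}
\item The dual is a median algebra under majority vote.
\item If $\C$ consists of all chains, then the dual is the vertex set of a Helly graph.
\item If $\C$ is $m$--gluable, then the dual is \emph{coarsely injective}: it satisfies the definition of injectivity once the radii in the conclusion are increased by a fixed constant.
\end{itemize}

Now let $P$ be a set of cuts of $S$. When speaking of sets of cuts, or of distinct cuts, we identify each cut with its reverse. Let $Z$ be the set of pairs $(s,\xi)$, where $s\in S$ and $\xi$ assigns to each $h\in P$ a halfspace $\xi(h)$ containing $s$. Each $h\in P$ gives a bipartition of $Z$, according to the value of $\xi(h)$. For two distinct cuts, two parts meet in $Z$ exactly when the corresponding halfspaces meet in $S$. As $h<l<h$ is impossible, distinct cuts give distinct bipartitions. Moreover, the two notions of chain agree, and an ultrafilter is just a choice of pairwise intersecting halfspaces in $S$.

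If a chain $h_1<\dots<h_m$ separates two ultrafilters, then one chooses every $h_i^-$ and the other chooses every $h_i^+$. Since $\dist(h_1^-,h_m^+)\ge m-1$, we obtain the following.
\begin{itemize}
\item[$(\dagger)$] If every halfspace chosen by $\xi$ contains $s$, and every halfspace chosen by $\zeta$ is $r$--close to $s$, then every chain separating $\xi$ from $\zeta$ has size at most $r+1$.
\end{itemize}
In particular, the set of all chains is dualisable. Let $X_P$ be its dual, which is a Helly graph and a median algebra. Define $\iota:S\to X_P$ by letting $\iota(s)$ be any ultrafilter whose halfspaces all contain $s$.

\begin{proposition}\label{prop:dual}
Let $R\ge1$. If every gap of width at least $R$ is split by a member of $P$, then $\iota:S\to X_P$ is a quasimedian quasiisometry. The constants depend only on $R$ and uniform constants.
\end{proposition}

\begin{proof}
By $(\dagger)$, we have $\dist(\iota s,\iota t)\le\dist(s,t)+1$. Each halfspace chosen by $\mu(\iota s_1,\iota s_2,\iota s_3)$ contains two of the $s_i$, and so is $k$--close to $\mu(s_1,s_2,s_3)$. By $(\dagger)$ again, $\iota$ is $(k+1)$--quasimedian.

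Let $R_m=c^{-m-1}R$. A gap of width at least $R_m$ is split by a chain of $m$ members of $P$: take $m+1$ cuts from Corollary~\ref{cor:chains}, and split the gap between each consecutive pair by a member of $P$. Applying this to $(\{s\},\{t\})$ shows that
\begin{equation}\label{eq:proper}
\dist(s,t)\ge R_m\quad\Longrightarrow\quad\dist(\iota s,\iota t)\ge m.
\end{equation}
Let $\xi\in X_P$ and $s\in S$. Applying it to $(\{s\},\xi(h))$ shows that $\dist(s,\xi(h))<R_m$ for all $h\in P$, as soon as $m>\dist(\iota s,\xi)$. Theorem~\ref{thm:helly_convex} thus provides a point $\pi(\xi)\in S$ that is $D$--close to every $\xi(h)$. By $(\dagger)$ we have $\dist(\iota\pi(\xi),\xi)\le D+1$.

It now follows from~\eqref{eq:proper} that $\pi\iota$ is at bounded distance from the identity, and that $\pi$ sends adjacent vertices to points at bounded distance. Since $X_P$ has a graph metric, $\pi$ is a Lipschitz quasiinverse of $\iota$.
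\end{proof}

Recall that a \emph{quasiaction} of $G$ on $S$ is a family of $q$--quasiisometries $\phi_g$, for some $q$, such that $\phi_1$ is $q$--close to the identity and $\phi_g\phi_{g'}$ is $q$--close to $\phi_{gg'}$.

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
It suffices to prove the equivariant statement. We first make the standard reduction to an action. Join $(g,x)$ to $(g',x')$ in $G\times S$ whenever $\dist(x,\phi_{g^{-1}g'}x')\le r$. The group $G$ acts on this graph by left multiplication. For large $r$, the map $(g,x)\mapsto\phi_g(x)$ is a coarsely equivariant quasiisometry to $S$. After transporting the coarse median, we may therefore assume that $G$ acts on $S$ by $q$--quasimedian graph automorphisms, for some $q$.

Let $P_0$ be the set of all cuts for the choice $k=k_0$, and let $P$ be the set of their $G$--translates. Then $P$ is a set of cuts for the choice $k=k_0+q$. If $(U,V)$ is a gap for the latter choice, then $(\hull U,\hull V)$ is a gap for the former, and its width is smaller by at most $2\lambda$. By Proposition~\ref{prop:separation}, every sufficiently wide gap is split by a member of $P$, so Proposition~\ref{prop:dual} applies. The group $G$ acts on $X=X_P$ preserving both the metric and the median, and $\dist(g\iota(s),\iota(gs))\le1$ by $(\dagger)$.

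Finally, $X$ is coarsely injective, so it is coarsely dense in its injective hull \cite[Prop.~1.1]{HHP23}. The action extends to the injective hull by \cite[Prop.~3.7]{Lan13}.
\end{proof}

\begin{example}[Infinite rank]\label{eg:hilbert}
The coordinatewise median makes $\ell^2$ a geodesic coarse median space. Suppose that it were quasiisometric to an injective space $E$. Let $V\subset\ell^2$ be a finite-dimensional subspace, and let $B$ be any Banach space containing $V$. The quasiisometry is Lipschitz on a net in $V$, so this restriction extends to a Lipschitz map $B\to E$. Composing with a quasiinverse and the orthogonal projection gives a coarsely Lipschitz map $F:B\to V$ that moves points of $V$ a bounded amount. An ultralimit of the maps $x\mapsto F(tx)/t$ as $t\to\infty$ is a Lipschitz retraction $B\to V$, with constant independent of $V$ and $B$. By \cite{Lin64}, there is a linear projection whose norm is at most that constant. This is impossible, because the projection constants of euclidean spaces are unbounded \cite{Gru60}.
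\end{example}

\subsection{Higher-rank hyperbolicity}

Following \cite[\S8]{PZ24}, a dualisable system of chains is \emph{$(n,\ell)$--separated} if it does not have $n+1$ elements, each of size greater than $\ell$, such that members of different elements always cross. Petyt--Zalloum ask whether the following holds.

\begin{proposition}\label{prop:higher}
The dual $X$ of an $m$--gluable, $(n,\ell)$--separated dualisable system of chains is $(n,\delta)$--hyperbolic for some $\delta$.
\end{proposition}

\begin{proof}
Suppose not. As $X$ is coarsely injective, \cite[Thm~1.4]{JL22} gives a constant $q$ such that $([-r,r]^{n+1},\ell^\infty)$ admits a $(1,q)$--quasiisometric embedding in $X$ for arbitrarily large $r$. The centres of the facets give points $x_{\pm1},\dots,x_{\pm(n+1)}$ with $\dist(x_i,x_{-i})\ge2r-q$, and $\dist(x_i,x_j)\le r+q$ for $j\ne\pm i$.

For each $i>0$, take an element of the system realising $\dist(x_i,x_{-i})$, and let $H^i_1\subset H^i_2\subset\cdots$ be its halfspaces in $X$ that contain $x_i$. If $t\le r-2q$ and $j\ne\pm i$, then $x_j\notin H^i_t$, for otherwise $\dist(x_j,x_{-i})\ge2r-q-t+1>r+q$.

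Let $i,j>0$ be distinct, and let $\frac12(r+q+m)<t,t'\le r-2q$. The points $x_i$, $x_j$, and $x_{-i}$ lie in the three quarterspaces of $H^i_t$ and $H^j_{t'}$ other than $H^i_t\cap H^j_{t'}$. If that one were empty, then gluing the two initial segments would give $\dist(x_i,x_j)\ge t+t'-m>r+q$. So the two walls cross. For large $r$ there are more than $\ell$ indices in this range, a contradiction.
\end{proof}

The set of all chains in a set $P$ of cuts is $(n,\rho)$--separated, by Lemma~\ref{lem:rank} and~\eqref{eq:add}. The space $X$ of Theorem~\ref{thm:injective} is therefore $(n,\delta)$--hyperbolic.

\section{Cubulating hulls}\label{sec:cubulating}

The main step towards Theorem~\ref{thm:strong} is the following selection result.

\begin{proposition}[Selection]\label{prop:selection}
Suppose that $S=\N_\tau(\hull A)$, where $A$ is finite. There is a finite set $P$ of cuts, no $n+1$ of which cross pairwise, such that every gap of width at least $R$ is split by a member of $P$. Here $R$ depends only on $|A|$, $\tau$, and uniform constants.
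\end{proposition}

We shall add cuts to $P$ one at a time. It is not enough to avoid creating $n+1$ pairwise crossing cuts at each step: we could get stuck with a wide, unsplit gap that crosses $n$ pairwise crossing members of $P$. We therefore treat wide unsplit gaps as cuts that may have to be added later, and forbid mixed families of cuts and gaps as well. Lemma~\ref{lem:exchange} shows that this stronger condition can be maintained.

Until the proposition is proved, we assume its hypothesis and allow constants to depend on $|A|$ and $\tau$.

\subsection{Sorting}

Call a gap \emph{anchored} if both of its sets meet $A$. A cut that splits an anchored gap is anchored. The next lemma is the only place where the hypothesis on $S$ is used.

\begin{lemma}\label{lem:anchor}
Every gap of width $r>c^{-2}(\tau+\lambda)$ has an anchored subgap of width at least $c^2r$.
\end{lemma}

\begin{proof}
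Given $(U,V)$, let $h_1<h_2$ be as in Corollary~\ref{cor:chains}. If $h_1^-$ missed $A$, then $A\subset h_1^+$, and Lemma~\ref{lem:hull}\eqref{i:near} would give $S=\N_{\tau+\lambda}(h_1^+)$. But $\dist(U,h_1^+)\ge c^2r$. Similarly, $h_2^+$ meets $A$, so $[h_1,h_2]$ is anchored.
\end{proof}

\begin{definition}[Sorted]
A sequence of gaps $[u_t,v_t]$, where $u_t=v_t$ is allowed, is \emph{increasing} if $v_t<u_{t'}$ whenever $t<t'$. It is \emph{sorted} if it is constant or increasing.
\end{definition}

Write $\sigma=\gamma c^6$, and fix $r_*>\max\{\rho/\sigma,\,c^{-2}(\tau+\lambda)\}$.

\begin{lemma}[Sorting]\label{lem:sort}
For each $m$ there exists $N'=N'(m,n,|A|)$ such that the following hold.
\begin{enumerate}
\item Suppose that a sequence of $N'$ anchored cuts does not contain $n+1$ distinct pairwise crossing cuts. After possibly reversing every term, it has a sorted subsequence of length $m$. \label{i:sort_cuts}
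\item Let $r\ge r_*$. After possibly reversing every term, any sequence of $N'$ gaps of width at least $r$ has a subsequence of length $m$ that becomes sorted on passing to subgaps of width at least $\sigma r$. \label{i:sort_gaps}
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{i:sort_cuts} After passing to a subsequence, there are $a,b\in A$ with $a\in h^-$ and $b\in h^+$ for every term $h$. Any two terms then either cross or are comparable under $<$. Colour each pair according to whether the terms agree up to reversal, increase, decrease, or are distinct and cross. Ramsey's theorem gives a long monochromatic subsequence, which cannot have the last colour. For the first colour, at least half of its terms are equal. For the third, reverse every term.

\eqref{i:sort_gaps} By Lemma~\ref{lem:anchor}, we can pass to subgaps $(U_t,V_t)$ of width at least $c^2r$, and to a subsequence, so that some $a,b\in A$ have $a\in U_t$ and $b\in V_t$ for all $t$. By Corollary~\ref{cor:chains}, $(U_t,V_t)$ is split by cuts $h^t_1<\dots<h^t_4$ such that each $[h^t_s,h^t_{s+1}]$ has width at least $c^6r$. By Ramsey's theorem we may assume that, for $s\in\{1,3\}$, each of the relations
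\[
h^{t'}_s<h^t_{s+1}\qquad\text{and}\qquad h^t_s<h^{t'}_{s+1}
\]
either holds for all $t<t'$ or fails for all $t<t'$. If the first fails for some $s$, then the gaps $[h^t_s,h^t_{s+1}]$ form a ladder. If the second fails, then their reverses form a ladder. In either case, Lemma~\ref{lem:ladder} gives an increasing sequence. Otherwise $h^t_1<h^1_2<h^1_3<h^t_4$ for all $t$, and so $[h^1_2,h^1_3]$ is a subgap of every term.
\end{proof}

\subsection{Selecting cuts}

Let $N_0$ be such that every colouring of the pairs from an $N_0$--element set with $2^{(n+1)^2}$ colours has a monochromatic subset of size five. Let $N$ be obtained from $N_0$ by $n$ applications of the function $N'$ of Lemma~\ref{lem:sort}. It is important that $N$ does not depend on any widths. Set $r_0=\rho$ and $w_0=1/c$, and for $j=0,\dots,n$ choose
\begin{equation}\label{eq:scales}
w_{j+1}=c^{-2N}\max\{r_j,w_j\},\qquad r_{j+1}>\max\{r_*,\,\sigma^{-1}(w_{j+1}+2\lambda)\}.
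\end{equation}

\begin{definition}[Admissible]
Let $P$ be a set of anchored cuts. A gap is \emph{free} if no member of $P$ splits it, in either orientation. For $0\le j\le n+1$, a \emph{$j$--obstruction} is a pairwise crossing family consisting of $j$ distinct members of $P$ and $n+1-j$ free gaps of width at least $r_j$. We call $P$ \emph{admissible} if it has no $j$--obstruction for any $j$.

For $0\le j\le n$, a cut $h$ is \emph{$j$--bad} if there is a pairwise crossing family consisting of $h$, of $j$ distinct members of $P$, and of $n-j$ free gaps of width at least $r_{j+1}$.
\end{definition}

Subgaps and reverses of free gaps are free. The exchange in the next proof is modelled on the alternating-path proofs of the theorems of K\H onig and Dilworth.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $P$ be admissible and let $0\le j\le n$. Every free gap $\g$ of width at least $w_{j+1}$ has a subgap of width at least $w_j$ that is not split by any $j$--bad cut.
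\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tighten}, we may assume that $\g$ has width at most $w_{j+1}+2\lambda$. By Corollary~\ref{cor:chains}, it is split by cuts $l_1<\dots<l_{2N}$ such that each $[l_s,l_{s+1}]$ has width at least $\max\{r_j,w_j\}$. Suppose that each $[l_{2t-1},l_{2t}]$ is split by a $j$--bad cut $h_t$. We shall produce a $j$--obstruction. Note that for $t<t'$ we have $h_t<h_{t'}$, and $[h_t,h_{t'}]$ is a free gap of width at least $r_j$.

For each $t$, let $\fa^0_t=h_t,\fa^1_t,\dots,\fa^n_t$ be a family witnessing that $h_t$ is $j$--bad, with $\fa^1_t,\dots,\fa^j_t\in P$. We call the sequence $(\fa^i_t)_t$ the $i^{\mathrm{th}}$ \emph{row}. Row $0$ is increasing. Apply Lemma~\ref{lem:sort} to rows $1,\dots,n$ in turn; its first part applies to rows $1,\dots,j$ because $P$ has no $(n+1)$--obstruction. This leaves $N_0$ values of $t$, and after reversing and passing to subgaps we have the following.
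\begin{itemize}
\item Each row is a sorted sequence $\fa^i_t=[u^i_t,v^i_t]$, with $u^i_t=v^i_t$ when $i\le j$.
\item For $i>j$, the gaps $\fa^i_t$ are free and have width at least $\sigma r_{j+1}$.
\item For each $t$, the gaps $\fa^0_t,\dots,\fa^n_t$ cross pairwise.
\end{itemize}
By the choice of $N_0$, we can pass to five values of $t$, relabelled $1,\dots,5$, such that for all $i,i'$ the relation $u^i_t<v^{i'}_{t'}$ either holds for all $t<t'$ or fails for all $t<t'$. Write $i\to i'$ if it holds and rows $i$ and $i'$ are both increasing. This relation is transitive, because $i\to i'\to i''$ gives $u^i_1<v^{i'}_2<u^{i'}_3<v^{i''}_4$.

\medskip\noindent\emph{Claim 1. If $i\ne i'$, then $\fa^i_1$ crosses $\fa^{i'}_2$ unless $i\to i'$.}

If either row is constant, then this follows from the third bullet point. Suppose that both are increasing, and write $\fa^i_t=(U^i_t,V^i_t)$. The set $V^i_1$ contains $V^i_2$, so it meets both $U^{i'}_2$ and $V^{i'}_2$. The set $U^{i'}_2$ contains $U^{i'}_1$, so it meets $U^i_1$. The remaining intersection $U^i_1\cap V^{i'}_2$ is empty exactly when $i\to i'$.

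\medskip\noindent\emph{Claim 2. There is no $i\ne0$ with $0\to i\to0$.}

For such an $i$ we would have $h_1<v^i_2<u^i_3\le v^i_3<u^i_4<h_5$, so $u^i_3$ and $v^i_3$ would split $\g$. If $i\le j$, then this contradicts freeness of $\g$. If $i>j$, then $\fa^i_3$ is a subgap of $\g$, and hence $\sigma r_{j+1}\le w_{j+1}+2\lambda$. This contradicts~\eqref{eq:scales}.

\medskip
Let $T=\{i\ne0:0\to i\}$. For $1\le i\le n$, set $\fb^i=\fa^i_1$ if $i\in T$, and $\fb^i=\fa^i_2$ otherwise. By transitivity, there is no arrow from $T$ to $\{1,\dots,n\}\smallsetminus T$, so the $\fb^i$ cross pairwise by Claim~1. There is no arrow from $0$ to $\{1,\dots,n\}\smallsetminus T$, so $h_1$ crosses every $\fb^i$. By Claim~2 there is no arrow from $T$ to $0$, so $h_2$ crosses every $\fb^i$. Hence the family
\[
[h_1,h_2],\ \fb^1,\dots,\fb^n
\]
is pairwise crossing. The gaps $[h_1,h_2],\fb^{j+1},\dots,\fb^n$ are free and have width at least $r_j$. The cuts $\fb^1,\dots,\fb^j\in P$ are distinct: this is given for two with the same value of $t$, and if $i\in T$ and $i'\notin T$, then $\fa^i_2$ crosses $\fb^{i'}$ but not $\fb^i$. We have found a $j$--obstruction, contradicting admissibility.
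\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:selection}]
The empty set is admissible by Lemma~\ref{lem:rank}. An obstruction involves only finitely many members of $P$, and a gap that is free for $P$ is free for each subset of $P$. Nested unions of admissible sets are therefore admissible, and there is a maximal admissible set $P$. As it has no $(n+1)$--obstruction, no $n+1$ of its members cross pairwise.

For $a,b\in A$, consider the cuts $h\in P$ that can be oriented with $a\in h^-$ and $b\in h^+$. Any two of them cross or are comparable, and chains have size at most $\dist(a,b)+1$. By Dilworth's theorem there are at most $n(\dist(a,b)+1)$ of them. So $P$ is finite.

Let $R=c^{-2}(w_{n+1}+\tau+\lambda)$, and suppose that some free gap has width at least $R$. By Lemma~\ref{lem:anchor}, there is an anchored free gap of width at least $w_{n+1}$. Apply Lemma~\ref{lem:exchange} with $j=n,n-1,\dots,0$ in turn. This yields an anchored free gap of width at least $w_0$ that is not split by a $j$--bad cut for any $j$. By Proposition~\ref{prop:separation} it is split by some cut $h$, which is anchored and is not in $P$. An obstruction for $P\cup\{h\}$ must have $h$ as one of its cuts, as otherwise it would be an obstruction for $P$. But a $(j+1)$--obstruction of this form shows that $h$ is $j$--bad. So $P\cup\{h\}$ is admissible, contradicting maximality.
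\end{proof}

\subsection{The cubical dual}

We return to an arbitrary $S$ of rank at most $n$.

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Let $A\subset S$ be finite, and let $H=\hull A$. We first make $H$ into a coarse median space. Let $p:S\to H$ be a closest-point map, let $\mu_H=p\mu$, and join two points of $H$ by an edge if they are $(L+2k)$--close. For $x,y\in H$, the map $p\mu(x,y,\cdot)$ sends a geodesic from $x$ to $y$ to a path in this graph. Hence $\dist_H\le\dist\le(L+2k)\dist_H$ on $H$, and $\mu_H$ is uniformly Lipschitz.

Given a finite set $B\subset H$, take $M,f,g$ as in Definition~\ref{def:cm}, with $M$ generated by $f(B)$. Every element of $M$ is then an expression in $f(B)$ whose length is bounded in terms of $|B|$. So $g(M)$ lies boundedly close to $H$, and $M,f,pg$ approximate $B$ in $H$. Thus $H$ has rank at most $n$, with uniform parameters. Moreover, each $y=\mu(\bar a;x)\in H$ is uniformly close to $\mu(\bar a;y)$ by transfer, and hence to $\mu_H(\bar a;y)$. The space $H$ therefore satisfies the hypothesis of Proposition~\ref{prop:selection} with a uniform $\tau$.

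Let $P$ be the resulting set of cuts of $H$. By Proposition~\ref{prop:dual}, the map $\iota:H\to X_P$ is a quasimedian quasiisometry, with constants depending only on $|A|$ and uniform constants. As $P$ is finite, the median algebra $X_P$ is the vertex set of Sageev's dual cube complex $Q$ \cite{Sag95,Rol98}, and $\dim Q\le n$. Any two cuts that separate a given pair of ultrafilters either cross or are nested. By Dilworth's theorem, $\dist_{X_P}\le\dist_Q\le n\dist_{X_P}$, where $\dist_Q$ is the combinatorial metric.

Let $Q'$ be the convex hull of $\iota(A)$ in $Q$. For $y\in H$ as above, $\iota(y)$ is boundedly close to $\mu(\iota\bar a;\iota y)\in Q'$, so $Q'$ is coarsely dense in $Q$. Let $f=\iota|_A$, and let $g$ be the restriction to $Q'$ of a quasiinverse of $\iota$. The set $g(Q')$ is at bounded Hausdorff distance from $H$, and so is coarsely convex. Thus $Q',f,g$ satisfy all the conditions of Definition~\ref{def:cm}.
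\end{proof}

\section{Bounded geometry}\label{sec:bounded}

In this section $S$ has bounded degree, and we assume nothing about its rank. Bounded degree limits the number of directions at a point that are orthogonal up to a fixed error. The difficulty is that the error in a quasimedian image of an $m$--cube may grow with $m$. We use the pigeonhole principle to find a projection that removes this error.

For $x,y,u,v\in S$, write $\langle x,y\mid u,v\rangle=\dist(\mu(x,y,u),\mu(x,y,v))$.

\begin{lemma}\label{lem:symmetric}
There is a constant $K_0=K_0(L,\kappa)$ such that $\langle x,y\mid u,v\rangle\le2L^2\langle u,v\mid x,y\rangle+K_0$ for all $x,y,u,v\in S$.
\end{lemma}

\begin{proof}
Let $x'=\mu(u,v,x)$ and $y'=\mu(u,v,y)$. For $w\in\{u,v\}$, the identity $\mu(x,y,w)=\mu(x,y,\mu(x',y',w))$ holds in median algebras. In $S$, both of the points $\mu(x',y',w)$ are $L\dist(x',y')$--close to $x'$. The result follows by transfer.
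\end{proof}

We also use the following observation, which is seen by applying $\mu(a,b,\cdot)$ to a path from $a$ to $b$.
\begin{itemize}
\item[$(\ddagger)$] If $0\le r\le\dist(a,b)$, then some $s\in S$ has $r\le\dist(a,\mu(a,b,s))\le r+L$.
\end{itemize}

\begin{proposition}\label{prop:no_cubes}
There exists $m$ such that for each $q$ there exists $T$ with the following property. Every $q$--quasimedian map $g:\{0,1\}^m\to S$ sends the endpoints of some edge to $T$--close points.
\end{proposition}

\begin{proof}
The following identities hold in median algebras, where $\psi=\mu(x,y,\cdot)$ in the first, and $z=\mu(o,\mu(o,u,s),\mu(o,v,s'))$ in the second:
\begin{equation}\label{eq:ids}
\psi\mu(u,v,w)=\mu(\psi u,\psi v,\psi w),\qquad \mu(o,\mu(o,u,v),z)=z.
\end{equation}
Let $K\ge K_0$ be such that both hold in $S$ up to error $K$. Let $R=K+2KL+1$, and let $m\ge2$ exceed the size of every ball of radius $R+L$. None of these numbers depends on $q$.

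Let $a$, $b$, and $b_1,\dots,b_m$ be the images under $g$ of $(0,\dots,0)$, of $(1,\dots,1)$, and of the standard basis vectors. Suppose that every $\dist(a,b_i)$ is very large in terms of $m$ and $q$. For $i\ne j$, the point $a_{ij}=\mu(a,b_i,b_j)$ is $q$--close to $a$. Each coordinate of the map
\[
\Phi:x\mapsto\big(\mu(a,a_{ij},x)\big)_{i\ne j}
\]
therefore takes values in $\N_{Lq}(a)$. So $\Phi$ takes at most $\nu$ values, where $\nu$ is independent of $g$.

Let $T'$ be a number depending on $m$ and $q$, to be specified. By $(\ddagger)$, for each $i$ there are points $p^0_i,\dots,p^\nu_i$ of the form $\mu(a,b_i,s)$ that are pairwise at least $T'$ apart. Let $x_t=\mu(p^t_1,\dots,p^t_m;b)$. We claim that
\begin{equation}\label{eq:coordinates}
\dist\big(\mu(a,b_i,x_t),\,p^t_i\big)\le E,
\end{equation}
where $E$ depends on $m$ and $q$ but not on $T'$. Write $\approx$ for equality up to such an error, and let $\phi=\mu(a,b_i,\cdot)$. We have $\phi(b)\approx b_i$ and $\phi(p^t_i)\approx p^t_i$. For $j\ne i$, the first identity of~\eqref{eq:ids} gives $\phi(p^t_j)\approx\mu(a,a_{ij},\phi s)\approx a$. Using it repeatedly,
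\[
\phi(x_t)\approx\mu(\phi p^t_1,\dots,\phi p^t_m;\phi b)\approx\mu(a,\dots,p^t_i,\dots,a;b_i)\approx\mu(a,p^t_i,b_i)\approx p^t_i,
\]
which proves~\eqref{eq:coordinates}. Take $T'=2E+2L^2R+K$.

There are $t\ne t'$ with $\Phi(x_t)=\Phi(x_{t'})$. Let $\psi=\mu(x_t,x_{t'},\cdot)$, let $o=\psi(a)$, and let $y_i=\psi(b_i)$. Since $\langle a,a_{ij}\mid x_t,x_{t'}\rangle=0$, Lemma~\ref{lem:symmetric} gives $\dist(o,\psi a_{ij})\le K$. By~\eqref{eq:ids}, it follows that
\[
\dist\big(o,\mu(o,y_i,y_j)\big)\le2K\quad\text{for all }i\ne j.
\]
On the other hand, $\langle a,b_i\mid x_t,x_{t'}\rangle\ge T'-2E$ by~\eqref{eq:coordinates}, so Lemma~\ref{lem:symmetric} gives $\dist(o,y_i)\ge R$.

By $(\ddagger)$, there are points $z_i=\mu(o,y_i,s_i)$ with $R\le\dist(o,z_i)\le R+L$. By the choice of $m$, two of them coincide, say $z_i=z_j=z$. Then $z=\mu(o,z_i,z_j)$, so the second identity of~\eqref{eq:ids} shows that $z$ is $K$--close to $\mu(o,\mu(o,y_i,y_j),z)$. That point is $2KL$--close to $o$. Hence $\dist(o,z)<R$, a contradiction.
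\end{proof}

Niblo--Wright--Zhang showed that the absence of large coarse cubes bounds the rank \cite{NWZ19}. We include the short deduction.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $m$ be as in Proposition~\ref{prop:no_cubes}. Given a finite set $A$, take $M,f,g$ as in Definition~\ref{def:cm} with error $q=\kappa(|A|)$. We may assume that $M$ is generated by $f(A)$, so that $|M|$ is bounded in terms of $|A|$.

If $M$ has an $m$--cube, then some edge $xx'$ has $\dist(gx,gx')\le T$. Every parallel edge $yy'$ satisfies $y=\mu(y,y',x)$ and $y'=\mu(y,y',x')$, so $\dist(gy,gy')\le LT+2q$. Collapsing these edges gives a morphism onto a smaller median algebra $M'$, whose fibres are vertices and single edges. Compose $f$ with this morphism and $g$ with any section of it. The result is an approximation of $A$ by $M'$, with error bounded in terms of $q$. After at most $|M|$ such steps the rank is less than $m$, and the error is bounded in terms of $|A|$.
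\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The coarse median has finite rank by Theorem~\ref{thm:rank}, so Theorems~\ref{thm:injective} and~\ref{thm:strong} apply. In the invariant case, the quasiisometry from $G$ to the injective hull of $X$ is coarsely equivariant. It is thus at bounded distance from an orbit map, so the action is proper and cobounded.
\end{proof}

\section{Other directions}

\noindent\textbf{Global cubulation.}
The constants in Theorem~\ref{thm:strong} must depend on $|A|$, because the hyperbolic plane is not quasiisometric to a tree. If the dimension is allowed to exceed the rank, then a global statement is known for colourable hierarchically hyperbolic groups \cite{Pet21}. Does every coarse median group admit a quasimedian quasiisometry to a finite-dimensional CAT(0) cube complex? Our selection argument does not answer this, because Lemma~\ref{lem:sort} relies on the finite set $A$.

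\medskip
\noindent\textbf{Effective constants.}
The constants in Theorem~\ref{thm:strong} come from repeated use of Ramsey's theorem. In rank one, the error in tree approximation is logarithmic in $|A|$. It would be interesting to know the true rate of growth in higher rank.

\end{document}
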